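\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ghw}{\mathit{ghw}}
\newcommand{\fhw}{\mathit{fhw}}
\newcommand{\hw}{\mathit{hw}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Chk}{\textsc{Check}}
\newcommand{\Gap}{\textsc{Gap}}
\newcommand{\claim}[2]{\medskip\noindent\textsc{Claim #1.} \emph{#2}\par\smallskip\noindent\textsc{Proof of Claim #1.} }
\newcommand{\cqed}{\hfill$\diamond$\medskip}

\title{Approximation Thresholds for Generalized and\\ Fractional Hypertree Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gottlob, Lanzinger, Pichler, and Razgon proved that it is NP-complete to decide whether a hypergraph has generalized hypertree width ($\ghw$) at most $2$, and likewise for fractional hypertree width ($\fhw$). We ask how far this hardness extends when a decomposition of larger width is acceptable.

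For $\ghw$ we give the exact answer at every fixed width $k\ge2$. It is NP-hard to distinguish $\ghw\le k$ from $\ghw\ge 3k-3$, and if $\ghw\le k$, then a decomposition of width $3k-3$ can be found in polynomial time. For $\fhw$ we show that it is NP-hard to distinguish $\ghw\le2$ from $\fhw>3-\epsilon$. The constant $3$ is best possible unless NP has quasi-polynomial algorithms. For every rational $k\ge2$ and every $b<\max\{3k/2,\,2k-9\}$, it is NP-hard to distinguish $\fhw\le k$ from $\fhw>b$. In particular, deciding $\fhw\le k$ is NP-complete for all rational $k\ge2$, while it is tractable for $k<2$.
\end{abstract}

\section{Introduction and Background}

\noindent\textbf{Research Challenges Tackled.}
Conjunctive queries and constraint satisfaction problems can be evaluated in polynomial time once a generalized hypertree decomposition (GHD) or a fractional hypertree decomposition (FHD) of constant width is known \cite{GLS,GM}. The problems $\Chk(\mathrm{GHD},k)$ and $\Chk(\mathrm{FHD},k)$ ask whether a hypergraph has such a decomposition of width at most a fixed $k$. Gottlob, Mikl\'os, and Schwentick \cite{GMS} showed that the first problem is NP-complete for $k\ge3$. The main theorem of Gottlob, Lanzinger, Pichler, and Razgon \cite{GLPR} states that both are NP-complete for $k=2$. They extend this to rational $k\ge3$ and leave the other fractional values open.

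\begin{quote}
\textbf{Research Challenge 1:} For which rational $k$ is $\Chk(\mathrm{FHD},k)$ NP-hard?
\end{quote}

Applications rarely need a decomposition of optimal width. For $w\in\{\ghw,\fhw\}$ and constants $k\le b$, we therefore consider the following promise problem.

\medskip\noindent$\Gap(w,k,b)$\\
\begin{tabular}{ll}
\textbf{input:} & a hypergraph $H$;\\
\textbf{output:} & `yes' if $w(H)\le k$, and `no' if $w(H)>b$.
\end{tabular}\medskip

The results above concern $b=k$. In the other direction, the hypertree width $\hw$ can be checked in polynomial time for every fixed bound \cite{GLS}, and $\ghw\le\hw\le3\ghw+1$ \cite{AGG}. Hence $\Gap(\ghw,k,3k+1)$ is tractable.

\begin{quote}
\textbf{Research Challenge 2:} What is the least $b$ for which $\Gap(\ghw,k,b)$ is tractable?
\end{quote}

For $\fhw$, Marx \cite{Marx} achieved $b=O(k^3)$, and Korchemna, Lokshtanov, Saurabh, Surianarayanan, and Xue \cite{KLSSX} achieved $b=O(k\log^2k)$. The known inapproximability results that derive from set cover or treewidth (see \cite{FGT,KLSSX}) use instances of unbounded width, so they do not apply to fixed $k$.

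\begin{quote}
\textbf{Research Challenge 3:} For which $b$ is $\Gap(\fhw,k,b)$ NP-hard?
\end{quote}

\noindent\textbf{Background.}
Our reductions retain several ideas of \cite{GLPR}: a long path of bags driven by two families of ``clock'' vertices, adjacent vertex pairs that encode truth values, vertices that force edges to be used together, and the repetition of all checks until no truth value changes. We combine them with the long-code encoding of Label Cover. Decoding it through small sets of labels is an idea from promise constraint satisfaction \cite{AGH,BG,FKOS}.

Our algorithms are dynamic programs over candidate bags, as in \cite{BT,GLPR}. Building candidates from edges and components in several rounds is the idea behind soft hypertree width \cite{soft}. One step of our analysis is the usual halving argument with balanced separators \cite{AGG}.

\medskip\noindent\textbf{Main Results.}
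The hardness results are proved in Section~\ref{sec:hard} and the algorithms in Section~\ref{sec:alg}. We first answer Research Challenge 2 for every $k$.

\begin{quote}
\textbf{Main Result 1:} Let $k\ge2$ be an integer. Then $\Gap(\ghw,k,b)$ is NP-hard if $b<3k-3$ and tractable if $b\ge3k-3$. In the latter case a decomposition can be computed as well.
\end{quote}

For $\fhw$ we determine the threshold at the width considered in \cite{GLPR}.

\begin{quote}
\textbf{Main Result 2:} $\Gap(\fhw,2,b)$ is NP-hard if $b<3$, even when the yes-instances have $\ghw\le2$. It is solvable in quasi-polynomial time if $b>3$.
\end{quote}

At larger widths the hard ratio $b/k$ approaches $2$.

\begin{quote}
\textbf{Main Result 3:} For every rational $k\ge2$, $\Gap(\fhw,k,b)$ is NP-hard if $b<\max\{3k/2,\,2k-9\}$. The problem $\Chk(\mathrm{FHD},k)$ is NP-complete for every rational $k\ge2$ and tractable for every rational $k<2$.
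\end{quote}

This answers Research Challenge 1. We do not determine the exact threshold for $\fhw$ when $k>2$.

\section{Preliminaries}

A hypergraph $H=(V,E)$ has no isolated vertices, and $\|H\|$ denotes its size. Two vertices are adjacent in the \emph{primal graph} if they lie in a common edge. In a graph, $N(C)$ is the set of neighbors of $C$ outside $C$, and $N[C]=C\cup N(C)$. The \emph{components} of a vertex set are the vertex sets of the components of the subgraph it induces.

A \emph{tree decomposition} (TD) assigns bags of vertices to the nodes of a tree so that every edge lies in a bag and the nodes containing any given vertex form a subtree. The TDs of $H$ are those of its primal graph. For $B\subseteq V$, let $\rho(B)$ be the least number of edges covering $B$. Let $\rho^*(B)$ be the least total weight of a nonnegative edge weighting that gives each vertex of $B$ weight at least $1$. A GHD (FHD) of width $k$ is a TD together with covers witnessing $\rho(B)\le k$ (respectively $\rho^*(B)\le k$) for all bags $B$. The least such widths are $\ghw(H)$ and $\fhw(H)$.

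We use two standard facts. The first is the \emph{Helly property}: pairwise intersecting subtrees of a tree have a common node. In particular, every clique lies in a bag. The second is LP duality: if masses of total $W$ are placed on $B$ and no edge carries more than $L$, then $\rho^*(B)\ge W/L$. In particular, a set $B$ with $\rho^*(B)\le k$ contains at most $k$ pairwise non-adjacent vertices.

A \emph{blow-up} of a graph $G$ replaces each vertex by a clique of \emph{copies} and joins the cliques of adjacent vertices completely. The Helly property gives the following lemma.

\begin{lemma}\label{lem:blow}
Given a TD of a blow-up of $G$, put each vertex of $G$ into those bags that contain all its copies. The result is a TD of $G$.
\end{lemma}

\section{NP-Hardness}\label{sec:hard}

\begin{theorem}\label{thm:hard}
For every fixed $\epsilon>0$, it is NP-hard to distinguish
\begin{enumerate}
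\item[(a)] $\ghw(H)\le k$ from $\ghw(H)\ge3k-3$, for every integer $k\ge3$;
\item[(b)] $\ghw(H)\le2$ from $\fhw(H)>3-\epsilon$;
\item[(c)] $\ghw(H)\le k$ from $\fhw(H)>2k-8-\epsilon$, for every even $k\ge6$.
\end{enumerate}
\end{theorem}

The three reductions share one scheme, which we first describe informally. We lay out a time line and let each vertex be alive during an interval. Some vertices come in adjacent pairs, one alive early and one alive late. A decomposition must prolong one of the two, and this choice is a Boolean variable. At each time, only those choices that pass a local check can be covered by $k$ edges.

A single failed check costs little, because one edge from another time covers the offending vertices. We therefore nest the checks. Then many checks fail at the same time, and an edge from another time repairs only one of them. The three parts of the theorem arrange such nested gadgets in different ways.

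\subsection{The Source Problem}

A Label Cover instance consists of a bipartite graph with parts $X,Z$ and no isolated vertices, an alphabet $\Sigma$, and a map $\pi_{xz}\colon\Sigma\to\Sigma$ for each edge $xz$. A labeling $\varphi$ satisfies $xz$ if $\pi_{xz}(\varphi(x))=\varphi(z)$. The PCP theorem and parallel repetition \cite{ALMSS,Raz} give the following. For every $\delta>0$ there is an alphabet for which it is NP-hard to distinguish \emph{yes-instances}, where some labeling satisfies all edges, from \emph{no-instances}, where every labeling satisfies less than a $\delta$ fraction.

Fix an integer $s\ge2$ and take $\delta=(2s^2)^{-2}$. A no-instance then has no lists $L(v)\subseteq\Sigma$ of size at most $2s^2$ with $\pi_{xz}(L(x))\cap L(z)\ne\emptyset$ for all edges. Otherwise random labels from these lists would satisfy a $\delta$ fraction in expectation.

A \emph{variable} is a pair $(v,A)$ with $v\in X\cup Z$ and $A\subseteq\Sigma$. It can take two \emph{sides}, left and right. We call the elements of $X$ \emph{checks}. Check $x$ \emph{sees} each variable $(x,A)$, with \emph{trace} $A$. For each neighbor $z$, it also sees each variable $(z,A)$, with trace $\pi_{xz}^{-1}(A)$. At $x$, the labels in the trace \emph{permit} the left side and the other labels permit the right side.

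Suppose that every variable is assigned a side. For each variable seen by $x$, consider the set of labels that permit its side. Let $\cL_x$ be the family of these sets for the left variables, and $\cR_x$ for the right variables. The variables $(x,A)$ show that
\begin{equation}\label{eq:sides}
A\in\cL_x\quad\text{or}\quad\Sigma\setminus A\in\cR_x\qquad\text{for every }A\subseteq\Sigma.
\end{equation}
A \emph{transversal} of a family $\mathcal A$ is a set meeting all its members. Let $\val(\mathcal A)=\max_\nu\min_{A\in\mathcal A}\nu(A)$, where $\nu$ ranges over the probability distributions on $\Sigma$, and let $\val(\emptyset)=1$. By the minimax theorem, a nonempty $\mathcal A$ carries a distribution under which each label lies in a random member with probability at most $\val(\mathcal A)$.

\begin{lemma}\label{lem:decode}
In a no-instance, for every assignment of sides,
\begin{enumerate}
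\item[(i)] there is a check $x$ such that $\cL_x$ or $\cR_x$ has no transversal of size at most $s$;
\item[(ii)] there is a check $x$ with $\val(\cL_x)+\val(\cR_x)\le1+2/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) or (ii) fails.

\claim{A}{For every $x$, both families have value at least $1/s$, and one of them has a transversal $P_x$ of size at most $s$.}
If (i) fails, use the uniform distributions on the transversals. Now let (ii) fail. Let $p_L,p_R$ be the two values, attained by $\nu_L,\nu_R$. Then $p_L+p_R>1+2/s$, so both exceed $2/s$. Let $P$ consist of the labels that have probability more than $2/s$ under $\nu_L$ or $\nu_R$. Thus $|P|\le s$. Put $m_L=\nu_L(\Sigma\setminus P)$ and $m_R=\nu_R(\Sigma\setminus P)$. If $m_L<p_L$ or $m_R<p_R$, then $P$ is a transversal of the corresponding family.

Otherwise we may assume by symmetry that $m_R\ge m_L\ge p_L$. Order $\Sigma\setminus P$ by non-increasing ratio $\nu_R/\nu_L$, starting with the labels where $\nu_L=0$. Let $A$ be the longest prefix with $\nu_L(A)<p_L$. Then
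\[
\nu_R(A)\ \ge\ \frac{m_R}{m_L}\,\nu_L(A)\ \ge\ p_L-\frac2s\ >\ 1-p_R .
\]
So $A\notin\cL_x$ and $\Sigma\setminus A\notin\cR_x$, contrary to \eqref{eq:sides}. \cqed

Put $L(x)=P_x$. For $z\in Z$, fix a neighbor $x_0$ and optimal distributions for $\cL_{x_0}$ and $\cR_{x_0}$. Let $L(z)$ consist of the labels whose preimage under $\pi_{x_0z}$ has probability at least $1/s^2$ under one of the two. Then $|L(z)|\le2s^2$.

Consider an edge $xz$ and put $A=\pi_{xz}(P_x)$. If $P_x$ is a transversal of $\cR_x$, then $(z,A)$ is a left variable. If it is a transversal of $\cL_x$, then $(z,\Sigma\setminus A)$ is a right variable. In either case $\pi_{x_0z}^{-1}(A)$ belongs to $\cL_{x_0}$ or $\cR_{x_0}$, so it has probability at least $1/s$ under one of the two distributions. Since $|A|\le s$, the set $A$ meets $L(z)$. This is impossible for all edges of a no-instance.
\end{proof}

\subsection{The Reduction Scheme}

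\noindent\textbf{Gadgets.}
The time line consists of \emph{steps} $1,\dots,n$. Let $d=2s+1$, and let $M$ be one more than the number of variables. A \emph{block} is an interval that begins with its own \emph{opening step} and ends with its own \emph{closing step}. Between them, a block of depth $j<d$ consists of $M|X|$ consecutive blocks of depth $j+1$, its \emph{sub-blocks}. These form $M$ \emph{rounds}, and each round has one sub-block for each check. A block of depth $d$ is a \emph{cell}. Its interior is empty unless we place further gadgets there.

A \emph{gadget} consists of a block of depth $0$, called its \emph{span}, and two steps $\ell,r$, called its \emph{anchors}, such that $[\ell,r]$ contains the span.

\medskip\noindent\textbf{Tokens.}
Every \emph{token} has an interval of steps as its \emph{core}. For each gadget, each of its blocks $[\alpha,\beta]$ of depth less than $d$, and each variable, there is a \emph{left token} with core $[\ell,\alpha]$ and a \emph{right token} with core $[\beta,r]$. These two are \emph{partners}. There are also \emph{plain} tokens, which we identify with their cores. Let $G$ be the graph on the tokens in which two tokens are adjacent if they are partners or their cores intersect.

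\medskip\noindent\textbf{Options and slots.}
An \emph{option} at step $t$ chooses a label for every block of positive depth that contains $t$. Each option has $k$ \emph{slots} of its own, each \emph{anchored} at some step. There is one slot for each distinct anchor of the gadgets whose spans contain $t$. The remaining slots are anchored at $t$.

Let $o$ be an option at $t$, and let $v$ be a left or right token of a block $W$. We say that $o$ \emph{bans} $v$ if $t$ lies in a sub-block of $W$ whose check sees the variable of $v$, and the label chosen for this sub-block does not permit the side of $v$. A token is \emph{available} at $o$ if its core contains $t$, or if it is a token of a block containing $t$ and is not banned.

If $v$ is available at $o$, let $\sigma(v,o)$ be the set of slots of $o$ anchored in the core of $v$. Otherwise let $\sigma(v,o)=\emptyset$. Each of our constructions will satisfy
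\begin{equation}\label{eq:star}
\sigma(v,o)\ne\emptyset\quad\text{whenever $v$ is available at $o$.}
\end{equation}
For a token of a block containing $t$ this is automatic, since its core contains an anchor of its gadget. So we only have to check \eqref{eq:star} when $t$ lies in the core.

\medskip\noindent\textbf{The hypergraph.}
A \emph{pattern} for a token $v$ picks one slot from every nonempty set $\sigma(v,o)$. Number the slots of each option $1,\dots,k$, and put $K=kd\,2^{|\Sigma|+1}$. We use two kinds of patterns.
\begin{enumerate}
\item For every set $F$ of at most $3k$ slots, take one pattern that picks a slot outside $F$ whenever $\sigma(v,o)\not\subseteq F$.
\item For every tuple $(v_1,\dots,v_K)$ of tokens that includes $v$, take all patterns in which the number of the slot picked from $o$ depends only on the \emph{type} $(\sigma(v_1,o),\dots,\sigma(v_K,o))$, read as a tuple of subsets of $\{1,\dots,k\}$.
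\end{enumerate}
The vertices of $H$ are $6k$ \emph{copies} of each token for each of its patterns. Every slot gives an edge, which consists of the copies whose pattern picks it (empty edges are omitted). In addition, any two copies of equal or adjacent tokens form an edge of size two.

All tokens that pick a slot have its anchor in their cores. Hence the primal graph of $H$ is a blow-up of $G$. In our constructions, gadgets are nested to constant depth and there are polynomially many plain tokens. So $H$ can be computed in polynomial time for fixed $k$ and $s$.

\begin{lemma}\label{lem:yes}
For a yes-instance, $\ghw(H)\le k$.
\end{lemma}

\begin{proof}
Let $\varphi$ satisfy all edges, and assign the left side to $(v,A)$ if and only if $\varphi(v)\in A$. At each check $x$, the label $\varphi(x)$ permits the sides of all variables seen. In every pair of partners, prolong the token of the assigned side across its whole block. Now adjacent tokens have intersecting intervals. Taking at each step the copies of the tokens whose intervals contain it, we obtain a TD of $H$.

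At step $t$, consider the option that gives each sub-block with check $x$ the label $\varphi(x)$. All tokens of the bag are available at it. By \eqref{eq:star}, its $k$ slots cover the bag.
\end{proof}

A set $F$ of slots \emph{serves} a token $v$ if $\emptyset\ne\sigma(v,o)\subseteq F$ for some option $o$.

\begin{lemma}\label{lem:cost}
Let $B$ be a set of tokens and $\hat B$ the set of their copies.
\begin{enumerate}
\item[(a)] If $\rho(\hat B)<3k$, then some set of at most $\rho(\hat B)$ slots serves every token of $B$.
\item[(b)] Let masses of total $W\le3k$ be placed on at most $K$ tokens of $B$, and let $L\ge1$. Suppose that for each option $o$, the mass of every available token $v$ can be split among the slots in $\sigma(v,o)$ so that no slot receives more than $L$. Then $\rho^*(\hat B)\ge W/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F$ be the set of slots in a minimum cover, and let $v\in B$. The edges of size two in the cover cannot contain all $6k$ copies of $v$ with the pattern for $F$. So this pattern picks a slot in $F$, from some option $o$. This happens only if $\sigma(v,o)\subseteq F$.

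(b) Take a $K$-tuple containing the tokens with positive mass. We may use the same splitting for all options of the same type. For each such token, draw a pattern of the second kind at random, choosing the slot for each type with the probabilities given by the splitting. Divide the mass of the token among its patterns according to this distribution, and then evenly among the $6k$ copies. The edge of a slot carries exactly the mass that the slot received. An edge of size two carries at most $2W/(6k)\le1$. Now apply LP duality.
\end{proof}

\noindent\textbf{Sweeps.}
From now on we consider a no-instance and an arbitrary TD of $H$. We pass to the TD of $G$ given by Lemma~\ref{lem:blow} and identify nodes with their bags. For a set $Y$ of tokens, let $T(Y)$ be the subtree of nodes containing $Y$. For each step $t$, fix a node $u_t$ that contains all tokens whose cores contain $t$.

Let $J\subseteq[\ell,r]$ be an interval such that the plain tokens $[\ell,t]$ and $[t,r]$ exist for all $t\in J$. We call them \emph{clocks}. On the path from $u_\ell$ to $u_r$, a token whose core contains $\ell$ occupies an initial segment. A token whose core contains $r$ occupies a final segment. If two such tokens are adjacent, their segments meet by the Helly property.

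For $t\in J$, let $\tau(t)$ be the first node of this path that contains $[t',r]$ for all $t'\in J$ with $t'\le t$. We call $\tau$ the \emph{sweep} from $\ell$ to $r$. It moves monotonically along the path. The clock $[\ell,t]$ is adjacent to all these $[t',r]$, so $\tau(t)$ contains both $[\ell,t]$ and $[t,r]$.

The sweep \emph{follows} a gadget if two conditions hold for the steps $t$ of its span. First, $\tau(t)$ contains at least one token of every pair of partners of the gadget. Second, a left token of the gadget in $\tau(t)$ also lies in $\tau(t')$ for all earlier steps $t'$ of the span. By the observations above, $\tau$ follows every gadget with anchors $\ell,r$ and span inside $J$.

\begin{lemma}\label{lem:descent}
Let $\tau$ follow a gadget, and fix one of the conditions (i), (ii) of Lemma~\ref{lem:decode}. There are blocks $W_0\supset\dots\supset W_d$ of depths $0,\dots,d$, and for each $j<d$ sets $Y_j$ of left tokens and $Y'_j$ of right tokens of $W_j$, with the following properties.
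\begin{enumerate}
\item $|Y_j|,|Y'_j|\le2^{|\Sigma|}$, and $Y_j\cup Y_j'\subseteq\tau(t)$ for all $t\in W_{j+1}$.
\item For each token in $Y_j$ (in $Y_j'$), take the set of labels for $W_{j+1}$ that do not ban it. The resulting families $\cL_j$ (respectively $\cR_j$) satisfy \eqref{eq:sides} and the chosen condition.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0$ be the span, and suppose that $W_j$ is given. At step $t$, assign a variable the left side if its left token of $W_j$ lies in $\tau(t)$, and the right side otherwise. The token of the assigned side lies in $\tau(t)$, and each variable changes side at most once. So the assignment is constant throughout one of the $M$ rounds. Apply Lemma~\ref{lem:decode} to it, and let $W_{j+1}$ be the sub-block of the resulting check $x$ in that round. Take one token for each member of $\cL_x$ and of $\cR_x$.
\end{proof}

\subsection{Generalized Hypertree Width}

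The next lemma says that a gadget forces some tokens from before a cell and some tokens from after it into one bag.

\begin{lemma}\label{lem:bridge}
Consider a gadget with anchors $\ell,r$ whose clocks exist for all steps of its span. It has a cell $[\alpha,\beta]$ and there are sets $P,Q$ of tokens such that:
\begin{enumerate}
\item some node on the path from $u_\ell$ to $u_r$ contains $P\cup Q$;
\item each core in $P$ is $[\ell,\alpha']$ for an opening step $\alpha'\le\alpha$ of the gadget, and each core in $Q$ is $[\beta',r]$ for a closing step $\beta'\ge\beta$ of the gadget;
\item if a set $F$ of at most $s$ slots serves all tokens of $P$, then $F\supseteq\sigma(v,o)$ for some $v\in P$ and some option $o$ at a step in the core of $v$. The same holds for $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:descent} with condition (i), and let $W_d=[\alpha,\beta]$. Since $d=2s+1$, we may assume by symmetry that $\cL_j$ has no transversal of size at most $s$ for $s+1$ indices $j$. Let $P$ be the union of the corresponding sets $Y_j$, and let $Q=\{[\beta,r]\}$. Both lie in $\tau(\beta)$. Property~2 is clear, and so is property~3 for $Q$.

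Suppose that $F$ violates property~3 for $P$. For each of our indices $j$, all tokens of $Y_j$ are then served through options at steps of $W_j$. There are at most $s$ such options, since each has a slot in $F$. They cannot all lie in $W_{j+1}$, because their labels would form a transversal of $\cL_j$. So $F$ has a slot at a step of $W_j\setminus W_{j+1}$. These $s+1$ sets of steps are disjoint, which contradicts $|F|\le s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}(a)]
Let $s=3k-4$. Take an \emph{outer} gadget with span $[1,n]$ and anchors $1,n$. The interior of each of its cells consists of the spans $[p_1,q_1]$ and $[p_2,q_2]$ of two \emph{inner} gadgets, where $p_2=q_1+1$. The first has anchors $1,q_1$, and the second has anchors $p_2,n$. The plain tokens are the clocks of each gadget for the steps of its span, and the token $[q_1,p_2]$ for each outer cell.

\claim{A}{Let $o$ be an option at a step in the core of $v$. Then $|\sigma(v,o)|\ge k-2$. Moreover, $|\sigma(v,o)|\ge k-1$ if the core is $[1,c]$, where $c$ is an outer opening step or a step $q_1$, or if it is $[c,n]$, where $c$ is an outer closing step or a step $p_2$.}
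Let $t$ be the step of $o$. Outside the inner spans, $k-2$ slots are anchored at $t$. If $t\in[p_1,q_1]$, there are slots for $1,q_1,n$ and $k-3$ further slots anchored at $t$. Every core containing $t$ contains one of $1,q_1,n$. The second inner gadget is symmetric. For the listed cores $[1,c]$, every slot except the one for $n$ is anchored at a step at most $c$. The cores $[c,n]$ are symmetric. \cqed

In particular \eqref{eq:star} holds, and Lemma~\ref{lem:yes} handles yes-instances. For a no-instance, apply Lemma~\ref{lem:bridge} to the outer gadget to get a cell and sets $P_0,Q_0$. Then apply it to the two inner gadgets of that cell, to get cells $[\alpha_i,\beta_i]$ and sets $P_i,Q_i$ for $i=1,2$. Define
\begin{align*}
T_1&=T(P_0)\cup T(P_1\cup\{[1,q_1]\}), &
T_2&=T(Q_1)\cup T(\{[q_1,p_2]\})\cup T(P_2),\\
T_3&=T(Q_0)\cup T(Q_2\cup\{[p_2,n]\}), &
T_4&=T(\{[1,n]\}).
\end{align*}
These are subtrees. Indeed, the parts of $T_1$ share $u_1$, those of $T_3$ share $u_n$, and those of $T_2$ are linked through $u_{q_1}$ and $u_{p_2}$. All these nodes lie in $T_4$.

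The outer application of Lemma~\ref{lem:bridge} shows that $T_1$ meets $T_3$. The token $[1,q_1]$ lies in every node between $u_1$ and $u_{q_1}$, so the first inner application shows that $T_1$ meets $T_2$. Likewise $T_2$ meets $T_3$. By the Helly property, some bag $B$ belongs to all four subtrees.

Suppose that $\rho(\hat B)\le3k-4$, and let $F$ be as in Lemma~\ref{lem:cost}(a). Write $f(o)$ for the number of slots of $o$ in $F$. Lemma~\ref{lem:bridge} and Claim~A give the following options.
\begin{itemize}
\item From $T_1$: an option $o_1$ at a step at most $\alpha_1$ with $f(o_1)\ge k-2$, and an option $o_1'$ at a step at most $q_1$ with $f(o_1')\ge k-1$. If $P_0\subseteq B$, one option plays both roles. Otherwise they come from $P_1$ and $[1,q_1]$.
\item From $T_2$: an option $o_2$ at a step in $[\beta_1,\alpha_2]$ with $f(o_2)\ge k-2$.
\item From $T_3$: an option $o_3$ at a step at least $\beta_2$ with $f(o_3)\ge k-2$, and an option $o_3'$ at a step at least $p_2$ with $f(o_3')\ge k-1$.
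\item From $T_4$: an option $o^*$ with $f(o^*)=k$.
\end{itemize}
The options $o_1,o_2,o_3$ are distinct, and $o_1'\ne o_3'$. Remove from $F$ exactly $k-2$ slots of each of $o_1,o_2,o_3$. There remain at least one slot of $o_1'$, one of $o_3'$, and two of $o^*$. These are at least three slots, so $|F|\ge3(k-2)+3$, a contradiction.
\end{proof}

\subsection{Fractional Hypertree Width Two}

Suppose that Lemma~\ref{lem:descent} has been applied with condition (ii). If $Y_j\neq\emptyset$, the minimax theorem gives a distribution $\mu_j$ on $Y_j$ such that each label for $W_{j+1}$ leaves at most $\val(\cL_j)$ of its mass unbanned. Define $\mu_j'$ on $Y_j'$ in the same way.

\begin{proof}[Proof of Theorem~\ref{thm:hard}(b)]
Let $k=2$. Take one gadget with span $[1,n]$ and anchors $1,n$, together with all its clocks. Every core contains $1$ or $n$, so \eqref{eq:star} holds and Lemma~\ref{lem:yes} applies.

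For a no-instance, apply Lemma~\ref{lem:descent} with condition (ii) and fix $t\in W_d$. If $Y_j$ is empty, let $\mu_j$ be concentrated on the clock $[1,t]$. If $Y_j'$ is empty, let $\mu_j'$ be concentrated on $[t,n]$. Place the mass $\frac1d\sum_j(\mu_j+\mu_j')$ on the bag $\tau(t)$, and a further mass $1$ on the token $[1,n]$, which also lies in this bag. The total is $3$.

Consider an option at a step $t'$. If $t'\in W_{j+1}$, the available mass of $\mu_j+\mu_j'$ is at most $1+2/s$. If $t'\notin W_j$, it is at most $1$, since one of the two distributions is then entirely unavailable. At most one index $j$ falls under neither case. So the available masses $a$ of $\frac1d\sum_j\mu_j$ and $a'$ of $\frac1d\sum_j\mu'_j$ satisfy
\[
a,a'\le1\qquad\text{and}\qquad a+a'\le1+2/s+1/d .
\]
Send $a$ to the slot anchored at $1$ and $a'$ to the slot anchored at $n$. Split the mass of $[1,n]$ so as to balance the two slots. Each then receives $(1+a+a')/2\le1+2/s$. Lemma~\ref{lem:cost}(b) gives $\fhw(H)\ge3/(1+2/s)$, which exceeds $3-\epsilon$ for large $s$.
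\end{proof}

\subsection{Large Fractional Hypertree Width}

\begin{proof}[Proof of Theorem~\ref{thm:hard}(c)]
Let $h=k/2-2$. The gadget of \emph{level} $1$ has span $[2,n-1]$ and anchors $1,n$. For $i<h$, the interior of every cell $[\alpha,\beta]$ of a gadget of level $i$ is the span of a gadget of level $i+1$ with anchors $\alpha,\beta$. The plain tokens are $[1,t]$ and $[t,n]$ for all $t$. Every option has at least four slots anchored at its own step. So \eqref{eq:star} holds and Lemma~\ref{lem:yes} applies.

For a no-instance, let $\tau$ be the sweep from $1$ to $n$ with $J=[1,n]$. We choose nested gadgets $\Gamma_1,\Gamma_2,\dots$, beginning with the gadget of level $1$. Let $\Gamma_i$ have anchors $\ell,r$.

Suppose first that $\tau(t)$ contains $[1,\ell]$ or $[r,n]$ for some $t$ in the span of $\Gamma_i$. Then we stop and speak of a \emph{jump} at level $i$. In this case $[1,\ell]\in\tau(\ell+1)$ or $[r,n]\in\tau(r-1)$. So for some step $t^*$ of the span and some $c\in\{\ell,r-1\}$, the bag $\tau(t^*)$ contains both $[1,c]$ and $[c+1,n]$.

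Otherwise $\tau$ follows $\Gamma_i$. Indeed, for partners $y,y'$ of $\Gamma_i$, the tokens $[1,\ell],y,y',[r,n]$ form a path in $G$. Their subtrees therefore cover the path from $u_1$ to $u_n$, and $\tau(t)$ contains $y$ or $y'$. Also, the subtrees of $[1,\ell]$ and $y$ together cover an initial segment of that path, which gives the second condition. We apply Lemma~\ref{lem:descent} with condition (ii) to $\Gamma_i$ and call the resulting blocks \emph{chosen}. If $i<h$, let $\Gamma_{i+1}$ be the gadget in the chosen cell. If $i=h$, we stop and take any $t^*$ in the chosen cell.

Let $\Gamma_1,\dots,\Gamma_g$ be the gadgets with chosen blocks. Thus $g=i-1$ after a jump at level $i$, and $g=h$ otherwise. All their sets $Y_j,Y_j'$ lie in $\tau(t^*)$.

\medskip\noindent\textbf{The masses.}
For each of these gadgets and each $j<d$, choose $a,a'\ge0$ with
\[
a+a'=\frac4{1+2/s},\qquad a\cdot\val(\cL_j)\le1,\qquad a'\cdot\val(\cR_j)\le1 .
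\]
This is possible because $1/p+1/p'\ge4/(p+p')$. If one of the families is empty, the other contains $\emptyset$ by \eqref{eq:sides} and has value $0$. We then give the empty family coefficient $0$. Place the mass $(a\mu_j+a'\mu_j')/d$ on $\tau(t^*)$. After a jump at level $i$, also give mass $k-2i-2$ to each of $[1,c]$ and $[c+1,n]$. Since
\[
4h=4(i-1)+2(k-2i-2)=2k-8,
\]
the total mass lies between $(2k-8)/(1+2/s)$ and $2k-8$.

\claim{B}{For every option, the available mass can be split so that no slot receives more than $1+4/d$.}
Let $t$ be the step of the option. Send each available token whose block contains $t$ to the slot for the anchor of its gadget that lies in its core. Such a slot receives at most $1/d$ for each $j$ with $t\in W_{j+1}$. It receives at most $4/d$ for the index $j$ with $t\in W_j\setminus W_{j+1}$, if there is one. This is within the bound.

Let $m$ be the number of gadgets among $\Gamma_1,\dots,\Gamma_g$ whose spans contain $t$. We have used only the $2m$ slots for their anchors. Call the other $k-2m$ slots \emph{free}. Each remaining available token has $t$ in its core, and at most one of them is a clock.

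Suppose that there is a jump at level $i$ and $t$ lies in the span of $\Gamma_i$. Then $t$ lies in all chosen blocks, so only the clock remains. Its core contains the span of $\Gamma_i$, in which $k-2i$ free slots are anchored. These absorb its mass with load at most $1$.

Now consider all other cases. For all but at most one of $\Gamma_1,\dots,\Gamma_g$, the step $t$ lies either in the chosen cell or outside the interval between the anchors. Such a gadget has no remaining tokens. Hence the remaining mass is at most $4$, plus $k-2i-2$ after a jump at level $i$. Either way it is at most $k-2m$.

Every free slot is anchored at $t$, or in an unchosen cell of $\Gamma_m$ that contains $t$. No core of a remaining token has an endpoint in such a cell. So all free slots are anchored in all these cores, and we spread the remaining mass evenly over them. \cqed

By Lemma~\ref{lem:cost}(b), $\fhw(H)\ge(2k-8)/\bigl((1+2/s)(1+4/d)\bigr)$. This exceeds $2k-8-\epsilon$ for large $s$.
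\end{proof}

\subsection{All Rational Widths}

\begin{lemma}\label{lem:scale}
For every fixed rational $w\ge1$, one can compute from $H$ in polynomial time a hypergraph $H'$ with $\fhw(H')=w\cdot\fhw(H)$.
\end{lemma}

\begin{proof}
Write $w=p/q$ with integers $p\ge q\ge2$, and let $I=\{1,\dots,p\}$. Let $H'$ have vertex set $V\times I$ and the edges $e\times J$ for $e\in E$ and $q$-element sets $J\subseteq I$. A fractional cover $\gamma$ of $B$ gives one of $B\times I$, by putting weight $\gamma(e)/\binom{p-1}{q-1}$ on $e\times J$. A dual solution $y$ for $B$ gives one for $B\times I$, by putting mass $y(v)/q$ on $(v,i)$. Both totals are multiplied by $w$, so $\rho^*(B\times I)=w\rho^*(B)$. As $q\ge2$, the primal graph of $H'$ is a blow-up of that of $H$. The claim follows from Lemma~\ref{lem:blow}.
\end{proof}

\begin{corollary}\label{cor:rational}
For rational $k\ge2$ and $k\le b<\max\{3k/2,\,2k-9\}$, $\Gap(\fhw,k,b)$ is NP-hard. The problem $\Chk(\mathrm{FHD},k)$ is NP-complete for rational $k\ge2$ and tractable for rational $k<2$.
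\end{corollary}

\begin{proof}
For $b<3k/2$, scale Theorem~\ref{thm:hard}(b) by $k/2$. The bound $2k-9$ is larger only if $k>18$. Then let $k_0$ be the largest even integer not exceeding $k$, and scale Theorem~\ref{thm:hard}(c) for $k_0$ by $k/k_0<10/9$. This works because $(2k_0-8)k/k_0>2k-9$. For membership in NP, guess a TD and solve a linear program for each bag.

A bag with $\rho^*<2$ is a clique. So for $k<2$, we have $\fhw(H)\le k$ if and only if the primal graph is chordal and all its maximal cliques have $\rho^*\le k$. This can be tested in polynomial time.
\end{proof}

\section{Matching Algorithms}\label{sec:alg}

\begin{theorem}\label{thm:alg}
\begin{enumerate}
\item[(a)] For every integer $k\ge2$, there is a polynomial-time algorithm that, given $H$ with $\ghw(H)\le k$, computes a GHD of width at most $3k-3$.
\item[(b)] For every $2\le k<3$ and $\epsilon>0$, there is an algorithm with running time $\|H\|^{O(\log\|H\|)}$ that, given $H$ with $\fhw(H)\le k$, computes an FHD of width at most $2k-1+\epsilon$.
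\end{enumerate}
\end{theorem}

Main Results 1 and 2 follow from Theorems~\ref{thm:hard} and~\ref{thm:alg}. For the hardness in Main Result~1 at $k=2$, use Theorem~\ref{thm:hard}(b) and $\ghw\ge\fhw$.

The idea is to cut an optimal decomposition into paths. Along each path, every cover spends one edge above the path and one edge below it, which saves weight. The cuts are sparse enough that each can be approximated by a set with a short description.

\subsection{Candidate Sets}

We may assume that the primal graph $G$ of $H$ is connected. The \emph{cost} of a set is $\rho$ in part (a) and $\rho^*$ in part (b). We use a family $\cU$ of sets of cost at most $k$ such that $H$ has a TD in which every bag lies in a member of $\cU$.

In part (a), let $\cU$ consist of the unions of at most $k$ edges, and put $\theta=3k-3$.

In part (b), we use a standard sampling argument (cf.\ \cite{Alt}). Choose $\eta>0$ such that $k'=k/(1-\eta)$ is rational, $k'<3$, and $2k'\le2k+\epsilon$. Let $q>k^2\ln|V|/\eta^2$ be an integer of order $\log|V|$. For every sequence of $q$ edges, put into $\cU$ the set of vertices that lie in at least $q/k'$ of them. This set has cost at most $k'$. Suppose that $\rho^*(B)\le k$, and draw $q$ edges independently with probabilities proportional to an optimal cover of $B$. By Hoeffding's inequality and the union bound, the resulting set contains $B$ with positive probability. From now on we write $k$ for $k'$ and put $\theta=2k-1$.

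A set is \emph{simple} if it can be built from $V$ and members of $\cU$ by at most $\kappa$ operations. The operations are union, intersection, difference, taking the neighborhood, and taking one component. Every set that we call simple below needs a number of operations bounded in terms of $k$, and $\kappa$ is a constant large enough for all of them. The simple sets can be listed in time polynomial in $|\cU|+\|H\|$.

Inductively, a connected simple set $C$ is \emph{solvable} if there is a simple set $X$, called a \emph{move}, such that the bag $N(C)\cup(X\cap C)$ has cost at most $\theta$ and all components of $C\setminus X$ are solvable. A fixed-point iteration finds all solvable sets in time polynomial in $|\cU|+\|H\|$. If $V$ is solvable, the bags of the moves form a TD of cost at most $\theta$. So it remains to prove that $V$ is solvable.

\subsection{Cutting the Decomposition}

We start from a normal form that is familiar from minimal triangulations \cite{BT}.

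\begin{lemma}\label{lem:nf}
There is a rooted tree whose nodes $t$ carry connected sets $V_t$, sets $B_t$, and sets $U_t\in\cU$, such that:
\begin{enumerate}
\item $V_t=V$ at the root, $N(V_t)\subseteq B_t\subseteq N[V_t]$, and $B_t\subseteq U_t$;
\item the sets $V_{t'}$ of the children $t'$ of $t$ are the components of $V_t\setminus B_t$;
\item for each non-root $t$ there is a connected set $K_t$, disjoint from $N[V_t]$, with $N(V_t)\subseteq N(K_t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Turn the bags of the given TD into cliques, and let $G^*$ be a minimal chordal graph between $G$ and the resulting graph. Every clique of $G^*$ lies in a member of $\cU$. Let $S$ be a clique of $G^*$ and $C$ a component of $G-S$. Deleting from $G^*$ all edges between $C$ and $V\setminus N_G[C]$ leaves two chordal graphs glued along a clique, which is chordal. By minimality there are no such edges. So $G-S$ and $G^*-S$ have the same components, with the same neighborhoods.

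In a chordal graph, a connected set whose neighborhood is a clique contains a vertex adjacent to that whole neighborhood. This is the Helly property in a clique tree. Given $V_t$, let $B_t$ be a maximal clique of $G^*$ containing $N(V_t)$ and such a vertex of $V_t$. Then recurse on the components $C$ of $V_t\setminus B_t$. By the same fact and the maximality of $B_t$, some vertex of $B_t$ lies outside $N(C)$. Its component in $G^*-N(C)$ is the set required in property~3.
\end{proof}

Write $y\le x$ if $y$ is an ancestor of $x$ or equal to it, and let $[y,x)$ be the path from $y$ to $x$ without $x$. The sets $V_t$ of incomparable nodes are disjoint and non-adjacent, so each $U\in\cU$ meets at most $k$ of them. Also, $B_m\cap V_b=\emptyset$ unless $b\le m$.

Call a pair $y\le x$ \emph{tied} if every $m\in[y,x)$ satisfies
\[
U_m\cap V_x\ne\emptyset\qquad\text{and}\qquad U_m\not\subseteq N[V_y].
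\]
If $(y,x)$ is tied and $y\le y'\le x'\le x$, then $(y',x')$ is tied.

\begin{lemma}\label{lem:fence}
If $y\le b$ is not tied, there is a simple set $P$ with $V_b\subseteq P\subseteq V_y$.
\end{lemma}

\begin{proof}
Let $m\in[y,b)$ violate one of the conditions. If $U_m\cap V_b=\emptyset$, let $P$ be the component of $G-U_m$ containing $V_b$. It avoids $N(V_m)$, so it lies in $V_m$.

Now let $U_m\subseteq N[V_y]$. If $y$ is the root, take $P=V$. Otherwise let $K$ be the component of $G-U_m$ containing $K_y$. It avoids $N(V_m)$ and is not inside $V_m$, so $N[K]\cap V_m=\emptyset$. Let $P$ be the component of $G-N[K]$ containing $V_m$. Since $N(V_y)\subseteq N[K]$, we have $P\subseteq V_y$.
\end{proof}

We partition the tree into \emph{regions}. The root is a \emph{top}. The region of a top $y$ is the subtree of all $x$ such that $(y,x)$ is tied. The children of its nodes that lie outside it are said to \emph{hang} from it, and they are tops again. A region has at most $k$ leaves, because $U_y$ meets $V_x$ for each leaf $x\neq y$.

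In every region, \emph{mark} the top, the leaves, the branching nodes, and the children in the region of the branching nodes. These are $O(k)$ nodes. Each marked node $x$ has a \emph{piece}. If $x$ has exactly one child in its region, the piece is $[x,z)$, where $z$ is the next marked node below $x$ in the region. In this case $(x,z)$ is tied. Otherwise the piece is $\{x\}$. The \emph{exits} of $x$ are the children of nodes of the piece that lie outside the piece. They are marked and pairwise incomparable.

\begin{lemma}\label{lem:protect}
There are sets $D_x$ for the marked nodes $x$ such that:
\begin{enumerate}
\item $V_x\setminus U_x\subseteq D_x\subseteq V_x$;
\item $D_b\subseteq D_x$ for every exit $b$ of $x$;
\item $U\cap D_x$ is simple for every $U\in\cU$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D^0_x$ be the union of the sets $V_{x'}\setminus U_{x'}$ over the marked nodes $x'\ge x$ in the region of $x$. Each such set is a union of components of $G-U_{x'}$, and $U$ meets at most $k$ of these. So $U\cap D_x^0$ is simple.

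For a top $y$, at most $k$ hanging nodes $b$ satisfy $U_y\cap V_b\ne\emptyset$. Let $D_y$ be the union of $D_y^0$ and the sets given by Lemma~\ref{lem:fence} for these pairs $(y,b)$. Then $U\cap D_y$ is simple, and $V_b\subseteq D_y$ for every $b$ hanging from the region.

For any other marked node $x$, let $D_x$ be the union of $D_x^0$ and the sets $D_b$ for all $b\ge x$ hanging from its region. These $b$ are tops, and $U$ meets at most $k$ of their sets. This gives property~3. Properties 1 and 2 follow from the construction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

By property~1 of Lemma~\ref{lem:protect},
\begin{equation}\label{eq:boundary}
N[V_x]\setminus D_x\subseteq U_x\qquad\text{for every marked }x.
\end{equation}
So every component of $D_x$ is a component of $G-(U_x\setminus D_x)$ and is simple. We show by induction from the leaves that all these components are solvable. For the root $x$, the move $U_x\setminus D_x$ then shows that $V$ is solvable.

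Fix a marked node $x$ and a component $C$ of $D_x$. For a set $U$, let $U'$ be $U$ minus the sets $D_b$ of all exits $b$ of $x$. If $U\in\cU$, then $U'$ is simple, since $U$ meets at most $k$ of these sets. We have $U_x\setminus D_x\subseteq U_x'$, and $B_m\subseteq U_m'$ for every node $m$ of the piece.

\claim{A}{Let $b$ be an exit, and let $S$ be a simple set disjoint from $D_b$. Every component $C_1$ of $G-S$ with $C_1\subseteq V_b$ is solvable.}
Make the move $U_b\setminus D_b$. By \eqref{eq:boundary}, the bag lies in $U_b$. The remaining components lie in $D_b$ and their neighborhoods avoid $D_b$. So they are components of $D_b$, and the induction hypothesis applies. \cqed

If the piece has the form $\{x\}$ with all children as exits, make the move $U_x'$. The bag has cost at most $k$. Each remaining component is a component of $G-U_x'$ inside $V_b$ for some child $b$, so Claim~A applies.

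Now let the piece be $[x,z)$, and put $I=V_x\setminus N[V_z]$.

\claim{B}{The set $U_x'\cup U_z'$ has cost at most $2k-1$. For each $m\in[x,z)$, the set $U_m\cap I$ has cost at most $k-2$.}
Since $(x,z)$ is tied, a cover of $U_m$ puts weight at least $1$ on edges meeting $V_z$. These edges lie in $N[V_z]\subseteq N[V_x]$. It also puts weight at least $1$ on edges not contained in $N[V_x]$, and these miss $V_x$. The two groups are disjoint and both miss $I$, which proves the second statement.

By \eqref{eq:boundary}, $U_x'\cap N[V_z]\subseteq U_z'$. So we may drop the edges meeting $V_z$ from a cover of $U_x$ and add a cover of $U_z$. This proves the first statement. \cqed

Make the move $U_x'\cup U_z'$. This is allowed because $2k-1\le\theta$. Every remaining component $C_1$ is a component of $G-(U_x'\cup U_z')$. It avoids $N(V_z)$, so it lies in $V_z$ or in $I$. In the first case Claim~A applies. Assume therefore that $C_1\subseteq I$.

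If $k<3$, then $U_m\cap I=\emptyset$ for all $m\in[x,z)$ by Claim~B. So $C_1$ avoids all the sets $B_m$ of the piece. It therefore lies in $V_b$ for some exit $b$, and Claim~A applies. This completes part (b), and part (a) for $k=2$.

For part (a) with $k\ge3$, write $U_m=\bigcup\lambda_m$, where $\lambda_m$ is a set of at most $k$ edges. The proof of Claim~B gives a set $F$ of at most $2k-1$ edges with $(\bigcup F)'=U_x'\cup U_z'$. So the following claim, with $y=x$ and $w=z$, finishes the proof.

\claim{C}{Let $x\le y\le w\le z$, and let $F$ be a set of at most $2k-1$ edges. Every component $C_1$ of $G-(\bigcup F)'$ with $C_1\subseteq V_y\setminus N[V_w]$ is solvable.}
We use induction on the length of $[y,w)$. If $y=w$, there is no such component. Otherwise let $m$ be the deepest node of $[y,w)$ such that $m=y$ or at most $k-1$ edges of $F$ miss $V_m$. Let $m^+$ be its child towards $w$. Make the move $U_m'$. Since $C_1\subseteq I$, Claim~B shows that the bag has cost at most
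\[
(2k-1)+(k-2)=3k-3 .
\]
Let $C_2$ be a remaining component. It is a component of $G-\bigl((\bigcup F)'\cup U_m'\bigr)$ and avoids $B_m$. There are three cases.
\begin{itemize}
\item Case (1): $C_2\subseteq V_b$ for a child $b\ne m^+$ of $m$. Then $b$ is an exit, and Claim~A applies.
\item Case (2): $C_2\subseteq V_{m^+}$. Then $m^+\ne w$. By the choice of $m$, at least $k$ edges of $F$ miss $V_{m^+}$. So the set $F_1$ of edges of $F$ meeting $V_{m^+}$ has size at most $k-1$. All of $N(C_2)\setminus U_m'$ lies in $V_{m^+}$. Hence $C_2$ is a component of $G-(\bigcup(F_1\cup\lambda_m))'$, and we apply induction to $[m^+,w)$.
\item Case (3): $C_2\cap N[V_m]=\emptyset$. Then $m\ne y$, so the set $F_1$ of edges of $F$ missing $V_m$ has size at most $k-1$. All of $N(C_2)\setminus U_m'$ lies outside $N[V_m]$, and an edge containing such a vertex misses $V_m$. Hence $C_2$ is a component of $G-(\bigcup(F_1\cup\lambda_m))'$, and we apply induction to $[y,m)$.
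\end{itemize}
This proves Claim~C and Theorem~\ref{thm:alg}. \qed

\section{Conclusion and Future Work}

Under the promise $\ghw(H)\le k$, the least width that can be guaranteed in polynomial time is exactly $3k-3$ for every $k\ge2$, unless $\mathrm P=\mathrm{NP}$. For fractional hypertree width, the exact check is NP-complete at every rational width from $2$ on. The approximation threshold at width $2$ is $3$, unless NP has quasi-polynomial algorithms.

Two questions remain open. (i) What is the threshold for $\fhw$ when $k>2$? For $2<k<3$, our results place it between $3k/2$ and $2k-1$. For large $k$ we exclude every ratio below $2$, but we do not know whether ratio $2$ can be achieved. (ii) Can the algorithm of Theorem~\ref{thm:alg}(b) be made polynomial? Its only super-polynomial ingredient is the size of the sampled family $\cU$.

\end{document}
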